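\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\lip}{\mathrm{lip}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\EV}{\mathrm{Evol}}
\newcommand{\evol}{\mathrm{evol}}
\newcommand{\Der}{\delta^r}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\title{Smoothness of the Evolution Map\\and the Limits of Semiregularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

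\begin{abstract}
We settle the question whether semiregularity implies regularity in Milnor's infinite dimensional setting. We first show that the evolution map of a $C^k$-semiregular Lie group, once differentiable, is smooth along all smooth families with metrizable or Silva parameter space. Moreover, $C^k$-semiregularity implies $C^k$-regularity if the Lie algebra is metrizable, or if it is a Silva space and $k$ is finite. We then prove that the implication is false in general, for two independent reasons. There is a $C^0$-semiregular Lie group with complete Lie algebra and discontinuous exponential map, and there is one with continuous evolution map whose Lie algebra is not Mackey complete. We also construct an abelian Lie group modeled over the Fr\'echet space $\RR^\NN$ that has no exponential map. This answers Milnor's regularity question in the negative for Fr\'echet Lie groups.
\end{abstract}

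\tableofcontents

\section{Introduction}
Milnor \cite{MIL} called a Lie group regular if smooth curves in its Lie algebra can be integrated to curves in the group, and if the result depends smoothly on the integrand. Under this condition, much of Lie theory extends to locally convex modeling spaces. He asked whether the condition is automatic if the modeling space is complete, cf.\ \cite{FUN} and Problems II.1 and II.2 in \cite{KHN}. Gl\"ockner \cite{SEM} split off the existence part under the name semiregularity. This leads to a second question, namely, whether existence alone forces smooth dependence. We treat both questions in the setting of \cite{HG}, where modeling spaces need not be complete.

Let $G$ be a Lie group with Lie algebra $\mg$, let $k\in\NN\sqcup\{\lip,\infty\}$, and put $\cC_k:=C^k([0,1],\mg)$. The group $G$ is \emph{$C^k$-semiregular} if each $\phi\in\cC_k$ is the right logarithmic derivative of a $C^1$-curve $\EV(\phi)\colon[0,1]\to G$ starting at $e$. It is \emph{$C^k$-regular} if, in addition,
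\[
\evol_k\colon \cC_k\to G,\qquad \phi\mapsto\EV(\phi)(1)
\]
is smooth. We call $\mg$ \emph{$k$-complete} if it is integral complete (for $k=0$) or Mackey complete (for all other $k$).

By \cite{SEM,RGM}, a $C^k$-semiregular group with $k\in\NN\sqcup\{\infty\}$ is $C^k$-regular if and only if $\evol_k$ is continuous and $\mg$ is $k$-complete. In \cite{DIF}, Hanusch proved that semiregularity always gives continuity along Mackey convergent sequences. He deduced that $\evol_k$ has first directional derivatives if and only if $\mg$ is $k$-complete, and that semiregularity and regularity agree for Fr\'echet Lie groups. This left open whether the two conditions, continuity and $k$-completeness, hold automatically. For instance, completeness is kept as part of the definition of weak regularity in \cite{LAX}.

Our first result extends the differentiability theorem of \cite{DIF} to all orders. It also enlarges the class of modeling spaces for which both conditions are automatic, cf.\ Sect.~\ref{sec:smooth}.

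\begin{mainthm}\label{A}
Let $G$ be $C^k$-semiregular for $k\in\NN\sqcup\{\lip,\infty\}$.
\begin{enumerate}
\item[1)] Suppose that $\mg$ is $k$-complete. Let $U$ be an open subset of a metrizable locally convex space or of a Silva space. Then $\evol_k\circ\Phi$ is smooth for each smooth map $\Phi\colon U\to\cC_k$.
\item[2)] If $\mg$ is metrizable, then $\mg$ is complete and $G$ is $C^k$-regular.
\item[3)] If $\mg$ is a Silva space and $k\in\NN$, then $G$ is $C^k$-regular.
\end{enumerate}
\end{mainthm}

In the situation of 1), all iterated directional derivatives of $\evol_k$ exist, and $\evol_k$ maps smooth curves to smooth curves. The latter is the notion of smoothness used in the convenient setting \cite{COS}. Smoothness along straight lines was stated as an expectation in \cite{DIF}. For Silva spaces, a $C^1$-regularity criterion with additional hypotheses was given in \cite{SEM}. We do not decide whether 3) holds for $k\in\{\lip,\infty\}$.

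The remaining results show that the hypotheses of Theorem \ref{A} cannot be omitted. We begin with semiregularity itself. Abelian Lie groups without exponential map are known over spaces that are not Mackey complete \cite[Theorem B]{SEM}. The complete case is listed as open in \cite{GN}. It was recently settled by Han and Saluta \cite{HS}, who used Golod--Shafarevich algebras to construct a non-semiregular group $H$ modeled over $\mathbb{C}^{(\NN)}$, and showed that $C^\infty(S^1,H)\rtimes\RR$ has no exponential map. Their groups are neither metrizable nor abelian. We prove the following in Sect.~\ref{sec:frechet}.

\begin{mainthm}\label{B}
The additive topological group $c_0\times\RR^\NN$ admits a Lie group structure that is modeled over the Fr\'echet space $\RR^\NN$, and for which some element of the Lie algebra generates no one-parameter group. In particular, this Fr\'echet Lie group is not $C^k$-semiregular for any $k$.
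\end{mainthm}

Next, semiregularity does not imply regularity, even for complete modeling spaces. Thus Theorem \ref{A}.1) fails for arbitrary parameter spaces, cf.\ Sect.~\ref{sec:cont}.

\begin{mainthm}\label{C}
There exists a $C^0$-semiregular abelian Lie group with complete Lie algebra whose exponential map is discontinuous. In particular, $\evol_k$ is discontinuous for each $k\in\NN\sqcup\{\lip,\infty\}$.
\end{mainthm}

The completeness condition in the main theorem of \cite{DIF} is not automatic either, even if the evolution map is continuous, cf.\ Sect.~\ref{sec:compl}.

\begin{mainthm}\label{D}
There exists a $C^0$-semiregular abelian Lie group such that $\evol_0$ is continuous and $\mg$ is not Mackey complete. In particular, $\evol_k$ is not differentiable for any $k\in\NN\sqcup\{\lip,\infty\}$.
\end{mainthm}

The group in Theorem \ref{B} also answers two further questions of Milnor, cf.\ \cite{FUN}. For the first one, counterexamples were known over spaces that are not Mackey complete \cite[Theorem B]{SEM}.

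\begin{maincor}\label{E}
There exist non-isomorphic contractible Fr\'echet Lie groups with isomorphic Lie algebras. There also exists a continuous homomorphism between Fr\'echet Lie groups that is not smooth.
\end{maincor}

The material is arranged as follows:
\begin{itemize}
\item In Sect.~\ref{sec:prel}, we fix notation and state the results that we quote.
\item In Sect.~\ref{sec:smooth}, we prove Theorem \ref{A}.
\item In Sect.~\ref{sec:frechet}, we construct a chart on $c_0\times\RR^\NN$, and prove Theorem \ref{B} and Corollary \ref{E}.
\item In Sect.~\ref{sec:cont}, we restrict this chart to a subgroup, and prove Theorem \ref{C}.
\item In Sect.~\ref{sec:compl}, we prove Theorem \ref{D} by an independent construction.
\end{itemize}

\section{Preliminaries}\label{sec:prel}
\subsection{Conventions}
Locally convex spaces are real and Hausdorff, and differentiability is understood in Bastiani's sense \cite{HG}. We have $0\in\NN$, but sequences are indexed by $n\geq1$. We write $\omega\cong\RR^\NN$ for the space of all real sequences with the product topology, and $c_0$ for the Banach space of null sequences.

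For a Lie group $G$ modeled over $E\cong\mg$, we let $\Xi\colon\U\to\V\subseteq E$ denote a chart with $\Xi(e)=0$. Translations are denoted by $\mathrm{L}_g$ and $\mathrm{R}_g$. For $k\neq\lip$, the space $\cC_k$ carries the topology of uniform convergence of all derivatives of order at most $k$. As in \cite{DIF}, $\cC_\lip$ is topologized by the supremum seminorms together with the Lipschitz seminorms.

A sequence $\{z_n\}$ is \emph{Mackey convergent} to $z$ if there are $\lambda_n\to0$ such that, for each continuous seminorm $p$, there is $c_p$ with $p(z_n-z)\leq c_p\lambda_n$ for all large $n$. A space is $k$-complete if and only if it contains the Riemann integrals of all its $C^k$-curves. For $k=0$ this is the definition, and otherwise it is Theorem 2.14 in \cite{COS}.

\subsection{The Evolution Map}
The right logarithmic derivative $\Der(\mu)=\dd_\mu\mathrm{R}_{\mu^{-1}}(\dot\mu)$ satisfies $\Der(\mu\nu)=\Der(\mu)+\Ad_\mu(\Der(\nu))$. If $\iota\colon G\to(F,+)$ is a smooth homomorphism to a locally convex space, then
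\begin{equation}\label{hom}
\dd_e\iota\circ\Der(\mu)=\partial_t(\iota\circ\mu).
\end{equation}
Now let $G$ be $C^k$-semiregular. For $\phi,\psi\in\cC_k$, we have $\Ad_{\EV(\phi)^{-1}}(\psi)\in\cC_k$ by Lemma 13 in \cite{RGM}, and the product rule gives
\begin{equation}\label{prod}
\EV(\phi+\psi)=\EV(\phi)\cdot\EV\big(\Ad_{\EV(\phi)^{-1}}(\psi)\big).
\end{equation}
We will use the following results on such a group $G$.
\begin{itemize}
\item[I)] If $\{\phi_n\}$ is Mackey convergent to $\phi$ in $\cC_k$, then $\EV(\phi)^{-1}\EV(\phi_n)\to e$ uniformly on $[0,1]$ \cite[Theorem 1]{DIF}.
\item[II)] The map $\evol_k$ is differentiable, i.e., has all first directional derivatives, if and only if $\mg$ is $k$-complete. In this case, each $C^1$-curve $h\mapsto\phi_h\in\cC_k$ with $\phi_0=\phi$ and $\partial_h|_{h=0}\,\phi_h=\psi$ satisfies
\[
\textstyle\frac{\dd}{\dd h}\big|_{h=0}\evol_k(\phi_h)=\dd_e\mathrm{L}_{\evol_k(\phi)}\big(\int_0^1\Ad_{\EV(\phi)(s)^{-1}}(\psi(s))\,\dd s\big)
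\]
\cite[Theorems 2 and 3]{DIF}.
\item[III)] Let $\{g_n\}\subseteq G$, and let $\lambda_{m,n}\to0$ as $m,n\to\infty$. Suppose that, for each continuous seminorm $p$, there is $c_p$ with $p(\Xi(g_m^{-1}g_n))\leq c_p\lambda_{m,n}$ for all large $m,n$. Then $\{g_n\}$ converges \cite[Theorem 2]{RGM}.
\item[IV)] If $k\in\NN\sqcup\{\infty\}$, $\mg$ is $k$-complete, and $\evol_k$ is continuous at $0$, then $G$ is $C^k$-regular (\cite[Theorem 4]{RGM} with \cite[Theorems D and E]{SEM}).
\end{itemize}

\subsection{Standard Facts}\label{facts}
A \emph{Silva space} $E$ is the locally convex inductive limit of Banach spaces $E_1\subseteq E_2\subseteq\cdots$ with compact inclusions. We scale the norms such that the unit ball of $E_{n+1}$ contains twice that of $E_n$. The closure $B_n\subseteq E$ of the unit ball of $E_n$ is compact and absolutely convex. We recall the following properties, cf.\ \cite{FLO}. The space $E$ is complete, and carries the final topology with respect to the $E_n$. Each bounded set lies in some $B_n$, and each continuous curve $[0,1]\to E$ is a continuous curve in some $E_n$. Finite products of Silva spaces are Silva spaces.

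In a metrizable locally convex space, each convergent sequence is Mackey convergent. Consequently, a map on an open subset of a metrizable space or a Silva space is continuous if it preserves the limits of Mackey convergent sequences.

\begin{lemma}\label{sub}
Let $f\colon U\to F$ be a map from an open subset of a locally convex space to a locally convex space.
\begin{enumerate}
\item[a)] Suppose that $f$ is of class $C^n$, and that $f$ and its derivatives of order at most $n$ take values in a subspace $F_0\subseteq F$. Then $f$ is of class $C^n$ as a map to $F_0$.
\item[b)] Suppose that $F$ is sequentially complete, and carries the initial topology with respect to linear maps $L_i$ into locally convex spaces $F_i$. If each $L_i\circ f$ is smooth, then so is $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part a) is immediate from the definitions. In b), we regard $F$ as a subspace of $\prod_iF_i$, so that $f$ is smooth as a map to this product. Its derivatives are limits of sequences of difference quotients. By induction they lie in $F$, and a) applies.
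\end{proof}

\section{Smoothness}\label{sec:smooth}
In this section, we prove Theorem \ref{A}. Throughout, $G$ is $C^k$-semiregular.

\subsection{Integrals with Parameters}
We use a bootstrap of the kind behind Theorem E in \cite{SEM}, with I) in place of continuity of $\evol_k$. Let $\widetilde G:=\mg\rtimes_\Ad G$ be the tangent group, with multiplication $(X,g)(Y,h)=(X+\Ad_g(Y),gh)$. The map $\kappa\colon\widetilde G\to TG$, $(X,g)\mapsto\dd_e\mathrm{R}_g(X)$ is a diffeomorphism.

\begin{lemma}\label{tangent}
Suppose that $\mg$ is $k$-complete. Then $\widetilde G$ is $C^k$-semiregular with $k$-complete Lie algebra, and its evolution map satisfies
\[
\textstyle\kappa\big(\widetilde{\evol}_k(\psi,\phi)\big)=\dd_e\mathrm{L}_{\evol_k(\phi)}\big(\int_0^1\Ad_{\EV(\phi)(s)^{-1}}(\psi(s))\,\dd s\big)\qquad\forall\,\phi,\psi\in\cC_k.
\]
\end{lemma}
\begin{proof}
As a locally convex space, the Lie algebra is $\mg\times\mg$. Put $\mu:=\EV(\phi)$. By $k$-completeness, $Z(t):=\int_0^t\Ad_{\mu(s)^{-1}}(\psi(s))\,\dd s$ defines a $C^1$-curve in $\mg$. The curve $\nu:=(0,\mu)(Z,e)=(\Ad_\mu(Z),\mu)$ starts at the identity, and the product rule gives
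\[
\Der(\nu)=(0,\phi)+(\Ad_\mu(\dot Z),0)=(\psi,\phi).
\]
Finally, $\kappa(\nu(1))=\dd_e\mathrm{L}_{\mu(1)}(Z(1))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}.1)]
Let $F\supseteq U$ be the parameter space. We show by induction on $n$ that $f:=\evol_k\circ\Phi$ is of class $C^n$, simultaneously for all $G,F,U,\Phi$ as in the statement.

Fix $z\in U$ and a continuous seminorm $p$ on $\cC_k$. Since $\dd\Phi$ is continuous at $(z,0)$, there is a continuous seminorm $q$ on $F$ with $p(\Phi(z')-\Phi(z))\leq q(z'-z)$ for all $z'$ near $z$. Thus $\Phi$ preserves Mackey convergence. By I) and Sect.~\ref{facts}, $f$ is continuous.

Suppose that the claim holds for $n$. By II) and Lemma \ref{tangent}, $f$ has directional derivatives, and its tangent map is
\[
Tf=\kappa\circ\widetilde{\evol}_k\circ\widetilde\Phi\qquad\text{with}\qquad\widetilde\Phi(z,v):=(\dd_z\Phi(v),\Phi(z)).
\]
The map $\widetilde\Phi$ is smooth on $U\times F$, and $F\times F$ is again metrizable or a Silva space. By the induction hypothesis for $\widetilde G$, the map $Tf$ is of class $C^n$. Hence $f$ is of class $C^{n+1}$.
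\end{proof}

\subsection{The Metrizable Case}
Here we combine III) with a category argument that goes back to Klee \cite{KLE}.

\begin{proof}[Proof of Theorem \ref{A}.2)]
The group $G$ is first countable, so that it admits a compatible left-invariant metric. Let $\{g_n\}$ be a Cauchy sequence for this metric, and let $p_1\leq p_2\leq\cdots$ be a fundamental system of seminorms on $E$. Choose $l_1<l_2<\cdots$ with
\[
g_m^{-1}g_n\in\U\quad\text{and}\quad p_j(\Xi(g_m^{-1}g_n))\leq1/j\qquad\forall\,m,n\geq l_j.
\]
Put $\lambda_{m,n}:=1/j$ for $l_j\leq\min(m,n)<l_{j+1}$. Then $p_i(\Xi(g_m^{-1}g_n))\leq\lambda_{m,n}$ holds for $m,n\geq l_i$, and $\{g_n\}$ converges by III).

Thus $G$ is completely metrizable, and so is $\V\cong\U$. Therefore $\V$ is a $G_\delta$-set in the completion $\overline E$. Choose $O\subseteq\overline E$ open with $O\cap E=\V$, and let $X\in O$. Both $\V$ and $X+\V$ meet the nonempty open set $O\cap(X+O)$ in a dense $G_\delta$-set. By Baire's theorem they intersect, whence $X\in E$. This shows $O\subseteq E$, so that $E=\overline E$.

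In particular, $\mg$ is $k$-complete. Since $\cC_k$ is metrizable, Part 1) applies to $\Phi=\mathrm{id}_{\cC_k}$.
\end{proof}

\subsection{The Silva Case}
Let $k\in\NN$, and let $\mg\cong E$ be a Silva space with $E_n,B_n$ as in Sect.~\ref{facts}. We consider the bounded absolutely convex sets
\[
\cB_n:=\{\phi\in\cC_k\mid\phi^{(j)}([0,1])\subseteq B_n\text{ for }0\leq j\leq k\}.
\]
The first lemma is a variant of a result of Mujica \cite{MUJ}.

\begin{lemma}\label{decomp}
For any numbers $\varepsilon_n>0$, the set $\bigcup_m\sum_{n\leq m}\varepsilon_n\cB_n$ is a neighbourhood of $0$ in $\cC_k$.
\end{lemma}
\begin{proof}
Put $\eta_n:=\varepsilon_n/(k+2)$. The set $V:=\bigcup_m\sum_{n\leq m}\eta_nB_n$ is a neighbourhood of $0$ in $E$. Let $\phi\in\cC_k$ be such that $\phi,\dots,\phi^{(k)}$ take values in $V$.

The curve $\phi^{(k)}$ is continuous in some $E_l$. It thus differs from a piecewise affine interpolant by a curve in $\eta_lB_l$. We decompose the finitely many values at the nodes according to the definition of $V$, and interpolate the summands. This gives a finite sum $\phi^{(k)}=\sum_n\psi_n$ with continuous curves $\psi_n$ in $2\eta_nB_n$. For $j<k$, we write $\phi^{(j)}(0)=\sum_nX_{j,n}$ as a finite sum with $X_{j,n}\in\eta_nB_n$.

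Define $\phi_n\in\cC_k$ by $\phi_n^{(k)}=\psi_n$ and $\phi_n^{(j)}(0)=X_{j,n}$ for $j<k$. Then $\phi=\sum_n\phi_n$, and Taylor's formula gives $\phi_n\in(k+2)\eta_n\cB_n$.
\end{proof}

\begin{lemma}\label{bounded}
For each $n$, the set $\cB_n':=\{\Ad_{\EV(\phi)^{-1}}(\psi)\mid\phi,\psi\in\cB_n\}$ is bounded in $\cC_k$.
\end{lemma}
\begin{proof}
Fix a neighbourhood $V_0\subseteq\V$ of $0$ that is closed in $E$. The sets $K_m:=\Xi^{-1}(V_0\cap B_m)$ are compact and contain $e$. We claim that there is an $m$ such that $\EV(\phi)$ takes values in $K_m$ for all $\phi\in\frac1m\cB_n$. Otherwise, there are $\phi_m\in\frac1m\cB_n$ and $t_m\in[0,1]$ with $g_m:=\EV(\phi_m)(t_m)\notin K_m$. By I), we have $g_m\to e$. A tail of the sequence $\{\Xi(g_m)\}$ is thus defined, lies in $V_0$, and is bounded. Then $g_m\in K_m$ for large $m$, which is a contradiction.

Fix such an $m$, and let $\phi\in\cB_n$. The curves $t\mapsto\frac1m\phi((i+t)/m)$ with $0\leq i<m$ lie in $\frac1m\cB_n$. Hence $\mu:=\EV(\phi)$ takes values in the compact set $K:=K_m\cdots K_m$ with $m$ factors. For each $C^1$-curve $\chi$ in $\mg$, we have
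\[
\partial_t\Ad_{\mu^{-1}}(\chi)=\Ad_{\mu^{-1}}(\dot\chi-[\phi,\chi]).
\]
For $j\leq k$, the $j$-th derivative of $\Ad_{\mu^{-1}}(\psi)$ is therefore $\Ad_{\mu^{-1}}$ applied to a fixed Lie polynomial in the derivatives of $\phi,\psi$ of order at most $j$. Since $K$ and $B_n$ are compact, its values lie in a compact set that is independent of $\phi,\psi\in\cB_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}.3)]
Let $U_0$ be a neighbourhood of $e$, and choose neighbourhoods $U_n$ of $e$ with $U_nU_n\subseteq U_{n-1}$. By I) and Lemma \ref{bounded}, there are $0<\varepsilon_n\leq2^{-n}$ such that $\EV(\chi)$ takes values in $U_n$ for each $\chi\in\varepsilon_n\cB_n'$.

Let $\phi=\phi_1+\dots+\phi_m$ with $\phi_n\in\varepsilon_n\cB_n$. Put $\sigma_0:=0$ and $\sigma_n:=\phi_1+\dots+\phi_n$. Since $\sigma_{n-1}\in\cB_n$, we obtain $\evol_k(\sigma_n)\in\evol_k(\sigma_{n-1})\,U_n$ from \eqref{prod}. Thus $\evol_k(\phi)\in U_1\cdots U_m\subseteq U_0$. By Lemma \ref{decomp}, $\evol_k$ is continuous at $0$. As $\mg$ is complete, IV) applies.
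\end{proof}

\section{A Fr\'echet Lie Group without Exponential Map}\label{sec:frechet}
Call a real function on a finite product of copies of $c_0$ and $\omega$ \emph{locally cylindrical} if, near each point, it is a smooth function of finitely many coordinates. Such functions are smooth. If $u$ is locally cylindrical, and $h$ is a continuous map with locally cylindrical coordinates, then $u\circ h$ is locally cylindrical. Functions of this kind are a classical tool on $c_0$, cf.\ \cite{BF}.

The spaces $c_0\times\omega$ and $\omega\times\omega$ are homeomorphic by the Anderson--Kadec theorem \cite{AND,KAD}. We need a homeomorphism that has locally cylindrical coordinates in both directions, and we construct it directly.

\subsection{A Construction}
Fix a smooth nondecreasing function $\beta\colon\RR\to[0,1]$ with $\beta=0$ on $(-\infty,1/2]$ and $\beta=1$ on $[1,\infty)$. For $(a,x)\in\omega\times\omega$ and $1\leq j\leq n$, let
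\[
g_{n,j}:=\frac1j+\frac{\mathrm{e}^{x_j}}n-a_n^2,\qquad\quad\Omega:=\{(a,x)\mid g_{n,j}>0\text{ for all }1\leq j\leq n\}.
\]
We give $\Omega$ the topology induced by $\omega\times\omega$. The point of this definition is that the fibres of $\Omega$ are products of open intervals, whether we fix $x\in\omega$ or $a\in c_0$.

\begin{lemma}\label{czero}
The map $(a,x)\mapsto a$ sends $\Omega$ continuously to $c_0$.
\end{lemma}
\begin{proof}
Given $(a,x)\in\Omega$ and $\varepsilon>0$, choose $j$, and then $M\geq j$, such that $1/j+\mathrm{e}^{x_j+1}/M<\varepsilon^2$. Each $(a',x')\in\Omega$ with $x_j'<x_j+1$ satisfies $|a_n'|<\varepsilon$ for all $n>M$. In particular, $a\in c_0$. Since the first $M$ coordinates are continuous, $\|a'-a\|_\infty\leq2\varepsilon$ holds near $(a,x)$.
\end{proof}

On $\Omega$, we define
\begin{equation}\label{coord}
b_{n,j}:=\frac{\beta(ja_n^2)}{g_{n,j}},\qquad
s_n:=a_n\Big(1+\sum_{j=1}^nb_{n,j}\Big),\qquad
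w_j:=x_j-\sum_{n\geq j}b_{n,j}.
\end{equation}
The last sum is finite because $a\in c_0$. The function $b_{n,j}$ is nonnegative and depends only on $(a_n,x_j)$. It is nondecreasing in $a_n^2$ and nonincreasing in $x_j$. We record that
\begin{equation}\label{small}
|a_n|\leq|s_n|,\qquad s_n=0\iff a_n=0,\qquad a_n^2\leq\tfrac1{2n}\implies s_n=a_n.
\end{equation}

\begin{lemma}\label{chart}
The maps
\[
P\colon\Omega\to\omega\times\omega,\quad(a,x)\mapsto(s,x)\qquad\text{and}\qquad Q\colon\Omega\to c_0\times\omega,\quad(a,x)\mapsto(a,w)
\]
are bijective. The map $\Xi:=P\circ Q^{-1}\colon c_0\times\omega\to\omega\times\omega$ is a homeomorphism, and all coordinates of $\Xi$ and $\Xi^{-1}$ are locally cylindrical.
\end{lemma}
\begin{proof}
\emph{The map $P$.} Fix $x\in\omega$. Then $(a,x)\in\Omega$ holds if and only if $a_n\in(-r_n,r_n)$ for all $n$, where $r_n>0$ is given by
\[
r_n^2=\min_{1\leq j\leq n}\big(1/j+\mathrm{e}^{x_j}/n\big).
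\]
On this interval, $s_n$ is a function of $a_n$ with $\partial s_n/\partial a_n\geq1$. Let $j$ realize the minimum. As $a_n\to\pm r_n$, we have $g_{n,j}\to0$, and eventually $\beta(ja_n^2)=1$ because $jr_n^2>1$. Hence $s_n\to\pm\infty$. This shows that $P$ is bijective. By the finite dimensional inverse function theorem, $a_n$ is a smooth function of $(s_n,x_1,\dots,x_n)\in\RR^{n+1}$. In particular, $P^{-1}$ is continuous.

\emph{The map $Q$.} For fixed $j$, the open sets
\[
O_{j,M}:=\{a\in c_0\mid\textstyle\sup_{n>M}a_n^2<\frac1{2j}\},\qquad M\geq j,
\]
cover $c_0$. For $a\in O_{j,M}$ and $n>M$, we have $g_{n,j}>0$ and $b_{n,j}=0$, whatever the value of $x_j$.

Fix $a\in c_0$. Then $(a,x)\in\Omega$ holds if and only if, for each $j$, we have $\mathrm{e}^{x_j}>n(a_n^2-1/j)$ for all $n\geq j$. For given $j$, only finitely many of these conditions are restrictive. They define an interval $(\rho_j,\infty)$ with $-\infty\leq\rho_j<\infty$. On it, $w_j$ is a function of $x_j$ with $\partial w_j/\partial x_j\geq1$. Thus $w_j\to\infty$ as $x_j\to\infty$. Moreover, $w_j\to-\infty$ as $x_j\to\rho_j$:
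\begin{itemize}
\item If $\rho_j=-\infty$, this follows from $w_j\leq x_j$.
\item Otherwise, $g_{n,j}\to0$ for some $n$ with $ja_n^2>1$, so that $b_{n,j}\to\infty$.
\end{itemize}
Hence $Q$ is bijective. By the inverse function theorem, $x_j$ is a smooth function of $(a_j,\dots,a_M,w_j)$ on $O_{j,M}\times\omega$.

\emph{The map $\Xi$.} We have just seen that each $x_j$ is locally cylindrical in $(a,w)$. The same then holds for $s_n$, which is a smooth function of $(a_n,x_1,\dots,x_n)$. In particular, $\Xi$ is continuous.

Conversely, each $a_n$ is locally cylindrical in $(s,x)$. By Lemma \ref{czero} and continuity of $P^{-1}$, the map $(s,x)\mapsto a\in c_0$ is continuous. For fixed $j$, it thus locally takes values in some $O_{j,M}$. There we have $w_j=x_j-\sum_{n=j}^Mb_{n,j}$, so that $w_j$ is locally cylindrical in $(s,x)$. In particular, $\Xi^{-1}$ is continuous as a map to $c_0\times\omega$.
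\end{proof}

\subsection{Proof of Theorem \ref{B}}
\begin{proof}[Proof of Theorem \ref{B}]
Let $G$ be the topological group $(c_0\times\omega,+)$, equipped with the global chart $\Xi\colon G\to\omega\times\omega\cong\RR^\NN$. In this chart, subtraction reads
\begin{equation}\label{diff}
D(y,y')=\Xi\big(\Xi^{-1}(y)-\Xi^{-1}(y')\big).
\end{equation}
The map $(y,y')\mapsto\Xi^{-1}(y)-\Xi^{-1}(y')\in c_0\times\omega$ is continuous and has locally cylindrical coordinates. By Lemma \ref{chart}, each coordinate of $D$ is locally cylindrical, hence smooth. Since the target is a product of lines, $D$ is smooth. Thus $G$ is a Lie group.

The inclusion $\iota\colon G\to(\omega\times\omega,+)$ is a homomorphism, and it is smooth because its coordinates $a_n,w_j$ are. We have $\Xi(0)=0$. By \eqref{coord}, each single identity $a_n=s_n$ or $w_j=x_j$ holds on some neighbourhood of $e$. Identifying $\mg$ with $\omega\times\omega$ via $\dd_e\Xi$, we thus have $\dd_e\iota=\mathrm{id}$.

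Let $X:=((1,1,\dots),0)\in\mg$. Suppose that $\mu\in C^1([0,\varepsilon],G)$ satisfies $\mu(0)=e$ and $\Der(\mu)=X$, for some $\varepsilon>0$. Then \eqref{hom} gives $\iota(\mu(t))=tX$. This is impossible, because $tX\notin c_0\times\omega$ for $t>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
The Lie groups $G$ and $(\omega\times\omega,+)$ are contractible, and $\dd_e\iota$ is an isomorphism of their Lie algebras. Only the second group has an exponential map, so that they are not isomorphic.

Next, the identity map from $G$ to the Fr\'echet space $c_0\times\omega$, with its usual manifold structure, is an isomorphism of topological groups. If it were of class $C^1$, then $\dd_e\iota$ would take values in $c_0\times\omega$ by the chain rule. This contradicts $\dd_e\iota=\mathrm{id}$.
\end{proof}

\begin{remark}
A connected abelian Lie group with Mackey complete Lie algebra is a quotient of its Lie algebra by a discrete subgroup, provided that it is regular or has a smooth exponential map, cf.\ \cite{MT,KHN}. A remark in Sect.~2 of \cite{HS} quotes this structure theorem without such a proviso. Theorem \ref{B} shows that the proviso is needed. \hfill$\ddagger$
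\end{remark}

\section{Failure of Continuity}\label{sec:cont}
We now shrink the group and its Lie algebra until each continuous curve becomes integrable.

\subsection{The Modeling Space}
Let $\cJ$ be the family of all sets of positive integers of density zero. It contains the finite sets, and is closed under subsets and finite unions. Each infinite set contains an infinite member of $\cJ$, and each member of $\cJ$ has nonempty complement.

A \emph{weight} is a sequence $\lambda$ of nonnegative numbers whose support belongs to $\cJ$. We let $\Lambda$ be the space of finitely supported sequences, equipped with the directed family of seminorms
\[
p_\lambda(s):=\sup_n\lambda_n|s_n|\qquad\text{for all weights }\lambda.
\]
The inclusion $\Lambda\to\omega$ is continuous. We write $\RR^M\subseteq\Lambda$ for the sequences supported in $\{1,\dots,M\}$.

\begin{lemma}\label{Lambda}
Each bounded subset of $\Lambda$ lies in some $\RR^M$, and $\Lambda$ is complete.
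\end{lemma}
\begin{proof}
Extend $p_\lambda$ to $\omega$ by the same formula, allowing the value $\infty$. Suppose that $B\subseteq\omega$ lies in no $\RR^M$. Then there are an infinite set $A\in\cJ$ and elements $s^{(n)}\in B$ with $s^{(n)}_n\neq0$ for $n\in A$. Put $\lambda_n:=n/|s^{(n)}_n|$ on $A$, and $\lambda_n:=0$ elsewhere. Then $\sup_Bp_\lambda=\infty$, which proves the first claim.

A Cauchy net $\{s^\alpha\}$ in $\Lambda$ has a coordinatewise limit $s\in\omega$, and $p_\lambda(s-s^\alpha)\to0$ holds for each weight. Hence $p_\lambda(s)<\infty$ for each weight. Taking $B=\{s\}$ above, we obtain $s\in\Lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
\begin{proof}[Proof of Theorem \ref{C}]
Let $G$ and $\Xi$ be as in Sect.~\ref{sec:frechet}, and let $H\subseteq G$ be the subgroup of all $(a,w)$ with $a$ finitely supported. By \eqref{small}, $\Xi$ restricts to a bijection from $H$ onto the complete space $\Lambda\times\omega$. We give $H$ the topology and the manifold structure for which this bijection is a global chart.

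\emph{$H$ is a Lie group.} We have to show that the map $D$ in \eqref{diff} is smooth as a map $(\Lambda\times\omega)^2\to\Lambda\times\omega$. Each coordinate of $D$ is smooth, which settles the second component. For $y=(s,x)$ and $y'=(s',x')$, write the first component as $s-s'+R(y,y')$. By \eqref{small}, we have
\begin{equation}\label{vanish}
|s_n|,|s_n'|\leq\tfrac1{4n}\quad\implies\quad R_n(y,y')=0.
\end{equation}
Indeed, the squares of $a_n$, $a_n'$ and $a_n-a_n'$ are then at most $1/(2n)$.

By Lemmas \ref{sub}.b) and \ref{Lambda}, it suffices to show that $(\lambda_nR_n)_n$ is a smooth map to $c_0$ for each weight $\lambda$. Fix a point whose components $s,s'$ lie in $\RR^M$. The conditions
\[
|s_n|,|s_n'|<\tfrac1{4n}\qquad\text{for all }n>M\text{ with }\lambda_n\neq0
\]
define a neighbourhood of this point, because they involve a set of indices in $\cJ$. On this neighbourhood, $\lambda_nR_n=0$ holds for all $n>M$ by \eqref{vanish}. The finitely many remaining coordinates are smooth, which proves the claim.

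The inclusion $H\to G$ is smooth, since it is continuous and linear in the charts. Thus $\iota|_H$ is smooth, and its differential at $e$ is the inclusion of the Lie algebra $\Lambda\times\omega$ into $\omega\times\omega$.

\emph{$H$ is $C^0$-semiregular.} Let $\phi\in C^0([0,1],\Lambda\times\omega)$, and extend $\phi$ to $\RR$ by constants. By Lemma \ref{Lambda}, it takes values in some $\RR^M\times\omega$. Then $\mu(t):=\int_0^t\phi(\tau)\,\dd\tau$ is a $C^1$-curve in the space $\RR^M\times\omega$, which is a subset of $H$. By \eqref{small} and Lemma \ref{chart}, $\Xi\circ\mu$ takes values in $\RR^M\times\omega$, and its coordinates are of class $C^1$. Hence $\mu$ is a $C^1$-curve in $H$, and $\Der(\mu)=\phi$ holds by \eqref{hom}.

\emph{The exponential map is discontinuous.} By the previous step, $\exp\colon\Lambda\times\omega\to H$ is the identity of the underlying set. The set $U:=\{(a,w)\in H\mid\|a\|_\infty<1\}$ is an open neighbourhood of $e$, because $H\to G$ is continuous. Let $\mathbf e_n$ denote the $n$-th unit vector. For each weight, there is an $n$ with $p_\lambda(\mathbf e_n)=0$. Each neighbourhood of $0$ in $\Lambda\times\omega$ thus contains some $(\mathbf e_n,0)$, whereas $\exp(\mathbf e_n,0)\notin U$.

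Finally, $\exp$ is the composition of $\evol_k$ with the continuous inclusion of the constant curves. Hence $\evol_k$ is discontinuous for each $k$.
\end{proof}

\section{Failure of Completeness}\label{sec:compl}
We will construct a sequentially complete space $W$, together with a chart that maps $W$ onto a hyperplane $E\subseteq W$ that is not Mackey complete. The construction uses distributions to linearize smooth maps, an idea familiar from free convenient vector spaces, cf.\ Sect.~23 in \cite{COS}.

\subsection{Distributions on the Sequence Space}
Let $\cA=\bigcup_nC^\infty(\RR^n)$ be the algebra of functions on $\omega$ that are smooth functions of finitely many coordinates. Let $\cD$ be the space of linear functionals on $\cA$ whose restriction to each Fr\'echet space $C^\infty(\RR^n)$ is continuous.

List all monomials in the coordinates as $m_1=1,m_2,\dots$, with repetitions allowed, such that $m_n$ depends only on $z_1,\dots,z_{n-1}$. Define
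\[
\theta(z):=(m_n(z))_n\qquad\text{and}\qquad\Theta(z):=z+\theta(z)\qquad\forall\,z\in\omega.
\]
The equation $\Theta(z)=y$ can be solved recursively, with $z_n$ a polynomial in $y_1,\dots,y_n$. Thus $\Theta$ is a diffeomorphism of $\omega$.

Since polynomials are dense in $C^\infty(\RR^n)$, the linear map $\cD\ni v\mapsto(\langle v,m_n\rangle)_n\in\omega$ is injective. \emph{We use it to regard $\cD$ as a subspace of $\omega$.} Then $\theta$ and all its derivatives take values in $\cD$, with
\begin{equation}\label{dirac}
\langle\theta(z),u\rangle=u(z),\qquad\langle\dd^l_z\theta(v_1,\dots,v_l),u\rangle=\dd^l_zu(v_1,\dots,v_l)\qquad\forall\,u\in\cA.
\end{equation}

For $z\in\omega$ and $i\geq1$, let $\cA_i(z)$ consist of all $u\in\cA$ that vanish outside the set
\[
\{z'\in\omega\mid|z_n'-z_n|<1/i\text{ for all }n\leq i\}.
\]
These spaces decrease with $i$. For $S\subseteq\omega$, we define
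\begin{align*}
\cD(S)&:=\{v\in\cD\mid\text{for each }z\in\omega\setminus S,\ v\text{ vanishes on some }\cA_i(z)\},\\
N(S)&:=\operatorname{span}\{\dd_z^l\theta(v_1,\dots,v_l)\mid z\in S,\ l\geq1,\ v_1,\dots,v_l\in\omega\}.
\end{align*}
Both vector spaces increase with $S$, and \eqref{dirac} shows $\theta(S)\cup N(S)\subseteq\cD(S)$.

\begin{lemma}\label{direct}
For $z\notin S$, the sum $\cD(S)+N(\{z\})+\RR\,\theta(z)$ is direct.
\end{lemma}
\begin{proof}
Suppose that $v=\nu+c\,\theta(z)\in\cD(S)$ with $\nu\in N(\{z\})$. Then $v$ vanishes on some $\cA_i(z)$. Choose $\chi\in\cA_i(z)$ with $\chi=1$ near $z$. By \eqref{dirac}, we have $\langle v,u\rangle=\langle v,\chi u\rangle=0$ for all $u\in\cA$. Hence $v=0$. It follows that $c=\langle v,1\rangle=0$, and then $\nu=0$.
\end{proof}

\subsection{A Construction}
\begin{lemma}\label{zorn}
There are a subspace $W\subseteq\omega$ and a subspace $E\subseteq W$ of codimension one with
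\[
W=\cD(W),\qquad\Theta(W)=E,\qquad N(W)\subseteq E.
\]
\end{lemma}
\begin{proof}
Consider all pairs $(S,f)$ of a set $S\subseteq\omega$ and a linear map $f\colon\cD(S)\to\RR$ with
\begin{equation}\label{pair}
S\subseteq\cD(S),\qquad f|_{N(S)}=0,\qquad f|_{\Theta(S)}=0.
\end{equation}
The first condition ensures $\Theta(S)\subseteq\cD(S)$, so that the last one makes sense. We order these pairs by inclusion and extension.

Put $z_*:=\Theta^{-1}(0)$, so that $z_*=-\theta(z_*)$. The set $\{z_*\}$ and the functional $\langle\cdot,1\rangle$ form such a pair, and $\langle z_*,1\rangle=-1$. Each nonempty chain $\{(S_\alpha,f_\alpha)\}$ has an upper bound: take $S=\bigcup_\alpha S_\alpha$, and extend $\bigcup_\alpha f_\alpha$ linearly from $\bigcup_\alpha\cD(S_\alpha)$ to $\cD(S)$. By Zorn's lemma, there is a maximal pair $(S,f)$ with $z_*\in S$ and $f(z_*)=-1$. We put $W:=\cD(S)$ and $E:=\ker f$.

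Let $z\in\omega\setminus S$ and $S':=S\cup\{z\}$. By Lemma \ref{direct}, for each $c\in\RR$ there is a linear extension $f_c$ of $f$ to $\cD(S')$ that vanishes on $N(\{z\})$ and satisfies $f_c(\theta(z))=c$.
\begin{itemize}
\item If $z\in W$, then $(S',f_c)$ satisfies \eqref{pair} for $c:=-f(z)$.
\item If $\Theta(z)\in E$, then $z=\Theta(z)-\theta(z)\in\cD(S')$, and $(S',f_c)$ satisfies \eqref{pair} for every $c$.
\end{itemize}
Both cases contradict maximality. Hence $W\subseteq S$ and $\Theta^{-1}(E)\subseteq S$. Together with \eqref{pair}, this gives $S=W$ and the three assertions.
\end{proof}

We equip $W$ with the initial topology with respect to the following linear maps:
\begin{itemize}
\item[i)] $v\mapsto\langle v,u\rangle\in\RR$, for each $u\in\cA$;
\item[ii)] $v\mapsto(\langle v,u_i\rangle)_i\in c_0$, for each $z\in\omega\setminus W$ and each choice of functions $u_i\in\cA_i(z)$.
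\end{itemize}
The sequences in ii) are finitely supported because $W=\cD(W)$. By i), the inclusion $W\to\omega$ is continuous. We give $E\subseteq W$ the subspace topology.

\begin{lemma}\label{W}
The space $W$ is sequentially complete. Moreover, let $U$ be open in a locally convex space, and let $h\colon U\to\omega$ be smooth with $h(U)\subseteq W$. Then $\theta\circ h\colon U\to W$ is smooth, and all its derivatives of positive order take values in $E$.
\end{lemma}
\begin{proof}
Let $\{v_m\}$ be a Cauchy sequence in $W$. By the Banach--Steinhaus theorem, it converges pointwise on $\cA$ to some $v\in\cD$. For each $z\notin W$, there is an $i_z$ such that all $v_m$ vanish on $\cA_{i_z}(z)$. Otherwise, we could choose $u_i\in\cA_i(z)$ and indices $m(i)$ with $\langle v_{m(i)},u_i\rangle=i$, and $\{v_m\}$ would be unbounded under a map of type ii). Thus $v$ vanishes on $\cA_{i_z}(z)$ as well, so that $v\in\cD(W)=W$. Under a map of type ii) belonging to $z$, the images of $v$ and of all $v_m$ are supported in $\{1,\dots,i_z\}$. Hence $v_m\to v$ in $W$.

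By \eqref{dirac}, the compositions of $\theta\circ h$ with the maps in i) and ii) are $u\circ h$ and $(u_i\circ h)_i$. The first is smooth. For the second, fix $y\in U$. Since $h(y)\neq z$, there are $n$ and $\varepsilon>0$ with $|h_n-z_n|>\varepsilon$ near $y$. On this neighbourhood, $u_i\circ h=0$ holds for all $i\geq\max(n,1/\varepsilon)$, so that $(u_i\circ h)_i$ is smooth. By Lemma \ref{sub}.b), $\theta\circ h\colon U\to W$ is smooth. Its derivatives can be computed in $\omega$. By the chain rule, those of positive order lie in $N(W)\subseteq E$.
\end{proof}

\subsection{Proof of Theorem \ref{D}}
\begin{proof}[Proof of Theorem \ref{D}]
Lemma \ref{W} shows that both
\[
\Theta\colon W\to W\qquad\text{and}\qquad\Psi:=\Theta^{-1}|_E\colon E\to W,\quad y\mapsto y-\theta(\Theta^{-1}(y))
\]
are smooth. In particular, $\Theta\colon W\to E$ is a homeomorphism. Let $G$ be the topological group $(W,+)$, with this homeomorphism as a global chart.

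\emph{$G$ is a Lie group.} In the chart, subtraction reads
\[
(y,y')\mapsto y-y'+\theta(\Psi(y)-\Psi(y'))-\theta(\Psi(y))+\theta(\Psi(y')).
\]
By Lemma \ref{W}, this is a smooth map $E\times E\to W$ whose derivatives of positive order take values in $E$. The map itself takes values in $\Theta(W)=E$. By Lemma \ref{sub}.a), it is smooth as a map to $E$.

The identity map $\iota\colon G\to W$ is a smooth homomorphism, since it reads $\Psi$ in the chart. By Lemma \ref{W}, the continuous linear maps $\dd_0\Theta$ and $\dd_{\Theta(0)}\Psi$ both send $E$ to $E$. They are restrictions of mutually inverse maps on $\omega$. Hence $\dd_e\iota$ is a topological isomorphism from $\mg$ onto $E$, and we use it to identify these spaces.

\emph{$G$ is $C^0$-semiregular, and $\evol_0$ is continuous.} Let $\phi\in C^0([0,1],E)$, and extend $\phi$ to $\RR$ by constants. Since $W$ is sequentially complete, $\mu(t):=\int_0^t\phi(\tau)\,\dd\tau$ is a $C^1$-curve in $W$. Then $\Theta\circ\mu$ is a $C^1$-curve in $W$ with values in $E$, and its derivative $\phi+\dd_\mu\theta(\phi)$ takes values in $E$ as well. By Lemma \ref{sub}.a), $\mu$ is a $C^1$-curve in $G$, and \eqref{hom} gives $\Der(\mu)=\phi$. Thus $\evol_0(\phi)=\int_0^1\phi(\tau)\,\dd\tau$. This map is continuous, because $G$ carries the topology of $W$.

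\emph{$\mg$ is not Mackey complete.} Fix $v\in W\setminus E$. The curve $\gamma(t):=\Theta(tv)$ is smooth in $W$ and takes values in $E$, whereas
\[
\dot\gamma(0)=v+\dd_0\theta(v)\notin E.
\]
Put $X_n:=n\,(\gamma(1/n)-\gamma(0))\in E$. By Taylor's formula, for each continuous seminorm $p$ on $W$, there is $c_p$ with $p(X_n-\dot\gamma(0))\leq c_p/n$ for all $n$. Hence $\{X_n\}$ is a Mackey--Cauchy sequence in $E$ without a limit in $E$.

Since integral completeness implies Mackey completeness, $\mg$ is not $k$-complete for any $k$. By II), no $\evol_k$ is differentiable.
\end{proof}

\end{document}
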